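\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{convention}{Convention}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CN}{\mathcal N}
\newcommand{\CL}{\mathcal L}
\newcommand{\CD}{\mathcal D}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CW}{\mathcal W}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fE}{\mathfrak E}
\DeclareMathOperator{\Div}{Div}
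\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{On stable irreducibility of Severi varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Severi varieties of any smooth complex projective surface are stably irreducible. All nodal curves of degree $d$ with $\delta$ marked nodes in a given linear system land in a single irreducible component once one adds to them a section by a hypersurface of degree $o(d)$. If the genus is at least $\varepsilon d^2$, then degree $O(\sqrt d)$ is enough.
\end{abstract}

\maketitle

\section{Introduction}

\begin{convention}
$S$ is a smooth complex projective surface with canonical class $K$ and invariants $p_g$ and $q$, and $H$ is a very ample class on $S$. Degrees are taken with respect to $H$. The genus $g(\Gamma)$ of an integral curve is that of its normalization. Nodal curves are reduced, but may be reducible.
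\end{convention}

The Severi problem asks for the irreducible components of the variety of irreducible curves with $\delta$ nodes in a linear system $|L|$ on $S$. Harris \cite{H86} proved that there is only one component if $S=\PP^2$, and Tyomkin \cite{Ty07} proved the same for Hirzebruch surfaces. Later results cover plane curves in positive characteristic \cite{CHT23}, rational curves on del Pezzo surfaces \cite{Te09}, and primitive classes on general K3 and abelian surfaces \cite{BL21,Zah22}.

On other surfaces irreducibility fails, and for several different reasons. The conjecture of \cite{Ty07} on toric surfaces turned out to be false \cite{Ty14,LT23}, and general surfaces of degree at least eight in $\PP^3$ carry reducible Severi varieties \cite{CC99}. The positive results that apply to wide classes of surfaces, such as \cite{Ke03,Bal19}, deal with nodes that can be put in general position. This requires $3\delta\le\dim|L|$.

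Our goal is to show that, on every surface and for every number of nodes, all the components merge after a small stabilization. Given a nodal curve $C\in|L|$ of degree $d$ with $\delta$ marked nodes, add to it a general curve $P\in|nH|$, keep the marked nodes, and smooth the rest. This produces a component of the Severi variety of $\delta$-nodal curves in $|L+nH|$. Theorem \ref{main} states that \emph{this component depends neither on $C$ nor on the marking}, provided that
$$\delta\le p_a(L)-\varepsilon d^2\qquad\text{and}\qquad n\ge\kappa\sqrt d,$$
where $\kappa=\kappa(S,H,\varepsilon)$ and $d$ is large. By Corollary \ref{allgenus}, $n=o(d)$ suffices with no restriction on $\delta$.

The bound on $n$ is the substance of the result. If $nd$ is larger than $\delta$, then one can simply move all the marks to $C\cap P$ and forget the geometry of $C$. In our range the stabilization changes the genus only by $O(d^{3/2})$, while $\delta$ may be of order $d^2$. Stable equivalence without such a bound was studied by Koll\'ar and Tian \cite{KT23} for stable maps to arbitrary varieties, and there are related results for symplectic curves \cite{AKS04}.

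The proof has two parts. Proposition \ref{gather} connects any two stabilized curves through curves with at least $\delta$ nodes. Proposition \ref{marks} shows that the marking is irrelevant. Its proof moves marks through triple points, as the T-moves of \cite{Ty07} do.

To prove the first proposition we gather the nodes, one point at a time, into ordinary points of multiplicity about $\sqrt d$, until the family becomes a linear system. The difficulty is that the curves may break and become non-reduced when a multiple point is imposed. On the plane and on Hirzebruch surfaces this is controlled by an exact dimension count, which is not available in general. We make no attempt to control the bad components. Instead we glue $P$ only to the components of large genus, and show that the local deformations at a point of such a component are then independent of all other degenerations (Lemma \ref{key}). The curve $P$ is not used up in the process, so it can serve at every step. Attaching curves in order to kill obstructions is a familiar device, see \cite{GHS03}. The proof of Lemma \ref{key} uses the idea of limit linear series \cite{EH86} and a count of slopes on the dual graph, as in \cite{Ba08}.

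We do not classify the components of the Severi varieties before stabilization, and we do not know whether the bound $\sqrt d$ is optimal. The example at the end of the paper shows that $n=0$ is not enough. We expect the following.

\begin{conjecture}
Theorem \ref{main} holds with a bound on $n$ that is independent of $d$.
\end{conjecture}

\section{Preliminaries}

Fix an integer $c\ge2$ such that $|K.\Gamma|\le(c-1)\deg\Gamma$ for every curve $\Gamma$. Fix $a_0$ such that, for $a\ge a_0-4$, the class $aH-K$ is ample and every line bundle algebraically equivalent to $aH$ separates subschemes of length five. We denote by $\Div_M$ the scheme of effective divisors algebraically equivalent to $M$.

\subsection{Deformation theory}

The facts collected here are standard. We refer to \cite{AC81,DH88,GLS07} for the background.

\begin{lemma}\label{adj}
Let $C$ be a reduced curve, possibly empty, with adjoint ideal $\mathfrak c\subset\CO_S$, and let $A$ be algebraically equivalent to $aH$, $a\ge a_0-4$. Then $\CO_S(C+A)$ and $\mathfrak c(C+A)$ have no higher cohomology. If $a\ge a_0$, then $\mathfrak c(C+A)$ is globally generated.
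\end{lemma}

\begin{proof}
Let $f:X\to C$ be the normalization. Both sheaves contain $\CO_S(A)$, and the quotients are $\omega_C(A-K)$ and $f_*\omega_X(A-K)$. So the vanishing follows from Kodaira's theorem and Serre duality. The last assertion follows by Castelnuovo--Mumford regularity.
\end{proof}

For $M=C+A$ as in the lemma, $\Div_M$ is a projective bundle over $\Pic^0S$, its tangent space at $D$ is $H^0(\CO_D(D))$, and
\begin{equation}\label{dimdiv}
\dim\Div_M=p_a(M)-1-K.M+p_g,\qquad h^1(\CO_D(D))=p_g .
\end{equation}
If $P\in\Div_{aH}$ is smooth, $a\ge a_0$, and $\Delta$ is an effective divisor of degree at most five on $P$, then $h^1(\CO_P(P-\Delta))=p_g$. By duality,
\begin{equation}\label{pad}
H^0(P,K|_P(\Delta))=H^0(S,K).
\end{equation}

\subsubsection{Curves with multiple points}
Fix $\mu\ge3$ and distinct points $x_1,\dots,x_N\in S$, and let $M$ be as above. Consider a reduced curve $D\in\Div_M$ with ordinary $\mu$-fold points at the $x_i$, and a set $Z$ of nodes of $D$. Let $f:X\to D$ be the partial normalization at the $x_i$ and at $Z$. Let $E$ be the set of the $N\mu$ points over the $x_i$, and put $\CN=\omega_X\otimes f^*K^{-1}$.

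\begin{definition}
The pair $(D,Z)$ is \emph{regular} if $H^0(X,f^*K(E))=H^0(S,K)$. The curve $D$ is \emph{admissible} if all its singular points other than the $x_i$ are nodes. An admissible curve is \emph{regular} if the pair consisting of $D$ and all its nodes is regular.
\end{definition}

\begin{lemma}\label{reg}
Let $(D,Z)$ be a regular pair.

\noindent{\rm(1)} The curves near $D$ that have multiplicity $\mu$ at the $x_i$, and on which the nodes $Z$ persist, form a smooth germ. Its tangent space is $H^0(X,\CN(-E))$, of dimension $p_a(X)-1-K.M-N\mu+p_g$. The nodes of $Z$ can be smoothed independently, keeping the multiple points.

\noindent{\rm(2)} The curves near $D$ that consist of $\mu$ smooth branches near each $x_i$, and on which the nodes $Z$ persist, also form a smooth germ. The nodal curves in this germ form a connected set, which is non-empty if $D$ is admissible.
\end{lemma}

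\begin{proof}
We have $f_*\CN(-E)=\mathfrak a\,\CO_D(D)$, where $\mathfrak a=\prod\mathfrak m_{x_i}^\mu\prod_{z\in Z}\mathfrak m_z$. By duality and \eqref{dimdiv}, regularity means that $\mathfrak a$ imposes independent conditions on $H^0(\CO_D(D))$. This gives (1).

The $\delta$-constant stratum of an ordinary multiple point is smooth, and its tangent space is given by the conductor \cite{DH88}. The conductor contains $\mathfrak m_{x_i}^\mu$, so the germ in (2) is smooth. Being nodal is a Zariski open condition. Finally, $H^0(\CN)\to\CN|_E$ is surjective, so the branches at the $x_i$ can be displaced independently.
\end{proof}

A \emph{stratum} is a component of the smooth variety of irreducible regular admissible curves in $\Div_M$ with a given number of nodes. For given $M$ and $x_i$ there are finitely many strata.

\subsubsection{Families of integral curves}
Define the \emph{weight} of an integral curve by $w(\Gamma)=g(\Gamma)-1+c\deg\Gamma$, and extend it additively to effective divisors. By adjunction and the Hodge index theorem,
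\begin{equation}\label{wt}
0<w(\Gamma)\le2c(\deg\Gamma)^2 .
\end{equation}

\begin{lemma}\label{weight}
{\rm(1)} An irreducible family of curves whose general member $\Gamma$ is integral has dimension at most $w(\Gamma)$.

\noindent{\rm(2)} Let $Y$ be a nodal curve, possibly disconnected, and let $Y\to S$ be a map with image cycle $G$ that contracts no connected component. Then $w(G)\le p_a(Y)-1+c\deg G$. In particular, the weight does not increase under specialization.
\end{lemma}

\begin{proof}
(1) The general tangent space embeds into the space of sections of the normal sheaf of the normalization modulo torsion \cite{AC81}. This is a line bundle of degree at most $2g-2-K.\Gamma$, so it has at most $\max(g,g-1-K.\Gamma)$ sections.

(2) The arithmetic genus of a connected nodal curve is at least the sum of the genera of its components. Now apply the Riemann--Hurwitz formula. The last assertion follows by stable reduction.
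\end{proof}

\subsection{Severi varieties and stabilization}

\begin{definition}
(1) The \emph{decorated Severi variety} $U_{L,\delta}$ parameterizes the pairs $(C,Z)$, where $C\in|L|$ is nodal and $Z$ is a set of $\delta$ nodes of $C$.

\noindent(2) We write $D_1\sim_\delta D_2$ if $D_1$ and $D_2$ lie in the same connected component of the space of nodal curves in $\Div_M$ having at least $\delta$ nodes.
\end{definition}

\begin{lemma}\label{stab}
Let $(C,Z)\in U_{L,\delta}$, $a\ge a_0$, and let $A\in|aH|$ be such that $C+A$ is nodal. Then $(C+A,Z)$ is a smooth point of $U_{L+aH,\delta}$. The irreducible component $\sigma_a(C,Z)$ containing it does not depend on $A$, and depends only on the connected component of $(C,Z)$. Its general point is an irreducible curve with exactly $\delta$ nodes.
\end{lemma}

\begin{proof}
By Lemma \ref{adj}, the set $Z$ together with any one further point imposes independent conditions on $|L+aH|$. Thus the point is smooth, and all the unmarked nodes disappear in a general deformation. The resulting curve is irreducible, since $A$ is connected and meets every component of $C$. The remaining assertions hold because the allowed curves $A$ form a dense open subset of $|aH|$.
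\end{proof}

For the same reason, the relation $\sim_\delta$ is preserved by adding a general very ample curve, and $\delta$ may then be increased by the number of the new nodes.

\section{The Result}

\begin{theorem}\label{main}
For any $\varepsilon>0$ there exists $\kappa=\kappa(S,H,\varepsilon)$ with the following property. Let $L$ be a line bundle of degree $d\ge\kappa$, let $\delta\le p_a(L)-\varepsilon d^2$, and let $n\ge\kappa\sqrt d$. Then the irreducible component $\sigma_n(C,Z)\subset U_{L+nH,\delta}$ is the same for all $(C,Z)\in U_{L,\delta}$.
\end{theorem}

\begin{proof}
We use the following two statements. The implied constants depend only on $S$, $H$ and $\varepsilon$.

\begin{proposition}\label{gather}
Let $C_1,C_2\in|L|$ be irreducible nodal curves with exactly $\delta$ nodes, of sufficiently large degree $d$ and of genus $g\ge\varepsilon d^2$. Then, for some $j=O(\sqrt d)$ and general $P,Q\in|jH|$, we have $C_1+P+Q\sim_\delta C_2+P+Q$.
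\end{proposition}

\begin{proposition}\label{marks}
Let $(D_1,Z_1),(D_2,Z_2)\in U_{M,\delta}$. If $D_1\sim_\delta D_2$, then $\sigma_a(D_1,Z_1)=\sigma_a(D_2,Z_2)$ for all $a\ge a_0$.
\end{proposition}

By Lemma \ref{stab}, $\sigma_{a+b}(C,Z)=\sigma_b(C',Z')$ for any $(C',Z')\in\sigma_a(C,Z)$. Given two points of $U_{L,\delta}$, apply $\sigma_{a_0}$ and pass to general points. We obtain two irreducible curves with exactly $\delta$ nodes, to which Proposition \ref{gather} applies with $\varepsilon/2$ in place of $\varepsilon$. By Proposition \ref{marks}, the theorem holds for $n\ge2j+2a_0$.
\end{proof}

\subsection{Proof of Proposition \ref{gather}}

We may assume that $\varepsilon\le1$ and $\delta>0$. Put $\varepsilon_1=\varepsilon^2/8c$, and call an integral curve \emph{large} if its weight is at least $\varepsilon_1d^2$. By \eqref{wt}, a large curve has degree at least $\varepsilon d/4c$. Let $\theta>0$ be a small constant, to be chosen in Lemma \ref{special}, and set
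$$\mu=\lfloor\theta\sqrt d\rfloor,\qquad N_0=\Big\lceil\delta\Big/\tbinom\mu2\Big\rceil,\qquad F=c(1+2H^2)d+N_0\mu+(d+2)(\sqrt d+1)+8 .$$
Let $j$ be the least integer such that $j\varepsilon d/4c>F$. Since $\delta=O(d^2)$, we have $F=O(d^{3/2})$ and $\sqrt d\le j=O(\sqrt d)$. Below, $M$ is either $L+jH$ or $L+2jH$, so that $H.M\le(1+2H^2)d$, and the number $N$ of multiple points never exceeds $N_0$.

\begin{definition}
(1) A \emph{frame} is a divisor $D_0=G+P$ together with a non-empty set $J\subset G\cap P$ of \emph{joints}. Here $G\in\Div_L$ is arbitrary, possibly non-reduced. The curve $P\in\Div_{jH}$ is smooth, is not a component of $G$, and misses the $x_i$. We require that
\begin{itemize}
\item[(F1)] at the joints $G$ is smooth and transversal to $P$;
\item[(F2)] any set of at most $p_g$ joints imposes independent conditions on $H^0(S,K)$;
\item[(F3)] any component of $G$ that meets $J$ is large and contains more than $F$ joints.
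\end{itemize}

\noindent(2) A \emph{double frame} $D_0=G+P+Q$ consists of a frame, a second curve $Q\ne P$ of the same kind, and a non-empty set of joints $J'\subset G\cap Q$ satisfying (F1) and (F2). We require that $J\cap Q=J'\cap P=\emptyset$, and that any component of $G$ meeting $J'$ meets $J$.

\noindent(3) A reduced curve $D$ close to $D_0$ is \emph{adapted} if it is smooth near the joints, and near every other point of $P$ it has a smooth branch which is a small perturbation of $P$. These branches form the \emph{$P$-sheet} of $D$. For a double frame we require the same for $Q$. We say that $D_0$ is an \emph{adapted limit} of a stratum $V$ if it is a limit of adapted curves from $V$.
\end{definition}

The existence of the $P$-sheet is a closed analytic condition. Indeed, near a point of $P$ choose coordinates $(\xi,\eta)$ with $P=\{\eta=0\}$. Over a small circle in the $\xi$-line, the part of $D$ close to $P$ is the graph of a function that depends holomorphically on $\xi$ and $D$. The required branch exists if and only if the negative Laurent coefficients of this function vanish.

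On a stratum the condition is also open, since the family is equisingular. Hence at an adapted limit the closure $\overline V$ has an irreducible analytic branch all of whose curves have a $P$-sheet (and a $Q$-sheet), and whose general curve is adapted. We call it an \emph{adapted branch}.

The \emph{index} of an irreducible curve $D$ adapted to a frame is
$$\gamma=g(D)-\big(g(P)-1+|J|\big).$$
For a double frame we also subtract $g(Q)-1+|J'|$. If $D$ is admissible then, by the genus formula, the number of its nodes that do not lie on the sheets is
\begin{equation}\label{free}
p_a(L)-\gamma-N\tbinom\mu2 .
\end{equation}

A \emph{test point} of $D_0$ is a point $x\ne x_1,\dots,x_N$ of one of the following two types:
\begin{itemize}
\item[(a)] $D_0$ is a frame, $x\notin P$, and only one component of $G$ passes through $x$. This component meets $J$ and has multiplicity at most $\sqrt d+1$ at $x$. We put $\ell=d+2$.
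\item[(b)] $D_0$ is a double frame, $x\in J'$, and $|J'|>p_g$. We put $\ell=1$.
\end{itemize}
Let $\xi$ be a general local coordinate at $x$, and let $W_0\subset D_0$ be the subscheme $\xi^\ell=0$ supported at $x$. The next lemma is the heart of the proof.

\begin{lemma}\label{key}
Let $D_0$ be a frame or a double frame with a test point $x$. Let $D_u$ be a holomorphic arc through $D_0$ such that $D_u$ is irreducible and adapted for $u\ne0$, and let $X_u$ be the normalization of $D_u$ outside a small neighborhood of $x$. Let $B_u\subset X_u$ be a family of effective divisors of degree at most $N_0\mu+4$. Assume that no point of $B_u$ tends to $x$ or to $J'$, and that at most four points tend to $P\cup Q$. Then

\noindent{\rm(1)} $H^0(X_u,f^*K(B_u))=H^0(S,K)$ for small $u\ne0$. This also holds without a test point, with $X_u$ the full normalization.

\noindent{\rm(2)} The limit in $H^0(\CO_{D_0}(D_0))$ of the subspaces $H^0(X_u,\CN(-B_u))$ maps onto $\CO_{W_0}(D_0)$.
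\end{lemma}

The proof is given at the end of this subsection. By part (1) and the curve selection lemma, \emph{any irreducible admissible adapted curve close enough to $D_0$ is regular}.

\begin{lemma}\label{transfer}
Let $\fB$ be an adapted branch of a stratum at $D_0$, and let $x$ be a test point near which the general curve of $\fB$ is smooth. Call a curve of $\fB$ \emph{tame} if, outside small neighborhoods of $x$ and $J'$, it has the same singularities as the general one.

\noindent{\rm(a)} Let $x$ be of type {\rm(a)}, with Tjurina number at most $d$. Then $D_0$ is a limit of tame curves $D$ with $(D,x)\cong(D_0,x)$. These curves are irreducible, they form regular pairs with their nodes away from $x$, and $\fB$ induces a versal deformation of the germ $(D,x)$ with the marked point $x$.

\noindent{\rm(b)} Let $x$ be of type {\rm(b)}. Then $D_0$ is a limit of tame curves having a node near $x$.
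\end{lemma}

\begin{proof}
(a) Write the equations of the curves near $x$ as Weierstrass polynomials in $\eta$, and let $\pi=(\pi_1,\dots,\pi_r):\fB\to\CC^r$ be their coefficients modulo $\xi^\ell$, shifted so that $\pi(D_0)=0$. The differential of $\pi$ is the restriction to the subscheme $\xi^\ell=0$.

Let $D$ be a tame curve close to $D_0$. The boundary circles of $D$ around $x$ can be joined along the component of $G$ through $x$. Since the general curve of $\fB$ is irreducible, so is $D$. By Lemma \ref{key}(1) and curve selection, $D$ forms a regular pair with its nodes away from $x$. The smooth germ of Lemma \ref{reg}(1) contains the germ of $\fB$ at $D$ and has the same dimension. Hence $\fB$ is smooth at $D$ with tangent space $H^0(X,\CN(-E))$.

Let $\Delta\subset X$ be the preimage of at most two smooth points or nodes of $D$ lying outside the chosen neighborhoods. By Lemma \ref{key}(2) and curve selection in the Grassmann bundle, every limit at $D_0$ of the spaces $H^0(X,\CN(-E-\Delta))$ maps onto $\CC^r$. Thus, for all such $D$ and $\Delta$,
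\begin{equation}\label{uniform}
d\pi:H^0(X,\CN(-E-\Delta))\to\CC^r\ \text{ has a right inverse of uniformly bounded norm.}
\end{equation}

We claim that, for every $k$, the germ $\{\pi_1=\dots=\pi_k=0\}$ has an irreducible subgerm $\fW$ of codimension $k$ in $\fB$ whose general curve is tame. Assume this for some $k<r$. By \eqref{uniform}, the tangent space of $\fW$ at a general point is cut out by $d\pi_1,\dots,d\pi_k$, and $\tau=\pi_{k+1}$ does not vanish identically on $\fW$. Let $\fE$ be a component of the divisor $\tau=0$ in $\fW$, and suppose that its general curve $D_e$ is not tame.

We may replace $\fW$ near $D_e$ by its normalization, and then by a cover ramified along $\fE$. So we may assume that $\fW$ and $\fE$ are smooth at $D_e$, and that $\fE$ is immersed in $\Div_M$. We construct a non-zero function $t$ that vanishes on $\fE$.

{\it Case 1: $D_e$ is not reduced.} Take a small disc transversal to a multiple component at a general point. Two of the points where $D\in\fW$ meets this disc collide along $\fE$. Let $t$ be the difference of their coordinates, and let $\Delta$ be their sum.

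{\it Case 2: $D_e$ is reduced.} Then the family is not equisingular at some point outside the chosen neighborhoods. Take a general local projection at this point. By Zariski's discriminant criterion \cite{Zar65}, the discriminant of the general $D\in\fW$ has two distinct roots that collide along $\fE$. Let $t$ be their difference. Each root is the projection of a node, of a smooth point with vertical tangent, or of one of the fixed points $x_i$. Let $\Delta$ be the preimage of the points of the first two kinds.

In both cases $dt$ vanishes on the tangent vectors that lie in $H^0(X,\CN(-E-\Delta))$. By \eqref{uniform}, at general points close to $D_e$ there are uniformly bounded vectors $v$, tangent to $\fW$, with $dt(v)=0$ and $d\tau(v)=1$. But $t$ is a unit times a power of the equation of $\fE$. So the tangent spaces to its level sets converge to the tangent space of $\fE$, on which $d\tau$ vanishes. This contradiction proves the claim.

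For $k=r$ we obtain tame curves whose equation agrees with that of $D_0$ modulo $\xi^{d+2}$. Since the Tjurina number is at most $d$, finite determinacy gives $(D,x)\cong(D_0,x)$. For the same reason $\xi^{d+2}\in(s)+\mathfrak m_x(s_\xi,s_\eta)$, where $s$ is the equation of $D$. Thus \eqref{uniform} implies versality.

(b) Near $x$ the curves of $\fB$ have the form $\xi\eta=\tau$ in suitable coordinates. At $D_0$ the differential $d\tau$ is the evaluation at $x$, up to a non-zero factor. Hence \eqref{uniform} holds for $\pi=\tau$ at the general points of $\fB$, and the argument above applies to $\fW=\fB$.
\end{proof}

Next we show that an adapted limit moves in a big family.

\begin{lemma}\label{family}
Assume that a frame is an adapted limit of index $g$ of a stratum $V$. Then there is an irreducible projective variety $T\subset\Div_L$ of dimension at least $g-F$ whose general point $G$ satisfies $w(G)\le g-1+cd$, and extends to a frame which is an adapted limit of $V$ of index $g$.
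\end{lemma}

\begin{proof}
On an adapted branch the curves have the form $\xi\eta=\tau_p$ near each joint $p$. A curve with all $\tau_p=0$ splits as $G'+P'$, where $P'\in\Div_{jH}$ is close to $P$. By Lemma \ref{reg}(1) and \eqref{dimdiv}, the divisors $G'$ vary in a family of dimension at least
$$\dim V-|J|-\dim\Div_{jH}=g-1-K.L-N\mu\ge g-F .$$
Let $\widetilde V$ be the normalization of $\overline V$. Consider the projective variety of triples $(v,G',P')$ such that $v\in\widetilde V$ lies over $G'+P'$. Let $\Theta$ be an irreducible component of it through our point, and let $T$ be its image in $\Div_L$.

On a dense Zariski open subset of $\Theta$, the curve $P'$ is smooth, is not a component of $G'$, and meets $G'$ transversally at a constant number of smooth points. Call such a point a joint if its parameter $\tau_p$ does not vanish identically on the germ $(\widetilde V,v)$. The variety $\widetilde V$ is locally irreducible. So the identical vanishing of $\tau_p$, or of the Laurent coefficients at the other points of $P'$, is an open and closed condition on this connected subset. Hence the general $v$ defines an adapted branch with $|J|$ joints. Conditions (F2) and (F3) hold near the original point, the latter by Lemma \ref{weight}(2), so they hold at the general point.

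Finally, take the stable limit along a general arc in an adapted branch. It contains $P'$, attached to the rest exactly at the joints. The rest has arithmetic genus $g$, and Lemma \ref{weight}(2) bounds the weight.
\end{proof}

\begin{lemma}\label{special}
Let $T$ be as in Lemma \ref{family}. If $\theta$ is small enough, then the general point $G$ of $T$ can be specialized to a divisor $G^*$ such that

\noindent{\rm(1)} every large component of $G^*$ has multiplicity one;

\noindent{\rm(2)} the limit of every large component of $G$ contains a large component;

\noindent{\rm(3)} some point $x\ne x_1,\dots,x_N$ lies on only one component of $G^*$, this component is large, and it has multiplicity between $\mu$ and $\sqrt d+1$ at $x$. Its Tjurina number and its $\delta$-invariant at $x$ are at most $d$.
\end{lemma}

\begin{proof}
Fix a curve $P_0\in|jH|$ and a general pencil in $|H|$, given by a rational function $\xi$. For a general $D=\{s=0\}$ in $\Div_M$, $M=L+jH$, the zeroes of $ds\wedge d\xi$ on $D$ form the \emph{polar cycle}, of degree $b=M.(K+M+2H)$. Replace $T$ by an irreducible projective variety $T_0$ dominating it, with two properties. First, the components of the general $G$ extend to families of divisors over $T_0$. Second, the map $G\mapsto G+P_0$ lifts to the closure in $\Div_M\times\Sym^bS$ of the graph of the polar cycle.

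At an isolated singular point where $\xi$ is a coordinate, the multiplicity of the resulting cycle is the intersection number $(s,s_\eta)$, provided this number is finite. We call it the \emph{polar number}. It bounds the Tjurina number, the $\delta$-invariant, and $m(m-1)$, where $m$ is the multiplicity.

We construct irreducible projective varieties $T_0\leftarrow T_1\leftarrow\cdots$. Over $T_i$ the divisor has the form $G_i+C_t$, where $G_i$ is constant and, for $i\ge1$, the general $C_t$ is integral. Let $w_i$ and $d_i$ be the weight and the degree of the general $C_t$, and let $n_i$ be the dimension of the family of the curves $C_t$. We start with $G_0=0$, and set $w_0=g-1+cd$.

Put $T_0'=T_0$. For $i\ge1$ choose a general point $x$, and require $C_t$ to have multiplicity at least $\mu$ at $x$. After fixing the linear equivalence class this is a linear condition. So it holds on an irreducible $T_i'\subset T_i$ over which $C_t$ has at least $n_i-q-\binom{\mu+1}2\ge n_i-\mu^2$ parameters.

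Consider the components of the general $C_t$ over $T_i'$, and call one \emph{new} if it is not a component of $G_i$. Let $h_i$ be $w_i$ minus the sum of the weights of the new components, each counted once. By Lemma \ref{weight}(2), $h_i$ is non-negative, and is at least the weight of any component that is multiple or not new. Choose a new component with the largest ratio of weight to degree. After a generically finite cover, fix all the other components at general values. This defines $T_{i+1}$, and the chosen component is the new $C_t$.

We stop after the first step $i\ge1$ at which the general $C_t$ over $T_i'$ is integral with polar number at most $d$ at $x$. At any other step $i\ge1$, either the degree drops, or the polar cycle acquires a new fixed point of multiplicity greater than $d$. So there are at most $2+d+b/d\le c_1d$ steps, where $c_1$ depends only on $S$ and $H$.

By Lemma \ref{weight}(1),
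$$0\le w_{i+1}-n_{i+1}\le w_i-n_i+\mu^2-h_i .$$
Choose $\theta$ with $c_1\theta^2\le\varepsilon_1/4$. Since $w_0-n_0\le cd+F=o(d^2)$, we get
\begin{equation}\label{loss}
w_{i+1}-n_{i+1}+h_0+\dots+h_i\le\varepsilon_1d^2/2 .
\end{equation}
The ratios $\rho_i=w_i/d_i$ satisfy $\rho_0\ge\varepsilon d$ and $\rho_{i+1}\ge\rho_i-h_i/d_i$. As long as $\rho_i\ge\varepsilon d/2$, we have $d_i\ge\varepsilon d/4c$ by \eqref{wt}, and so by \eqref{loss} the total decrease of the ratio is at most $\varepsilon d/4$. By induction, $\rho_i\ge\varepsilon d/2$ and $w_i\ge\varepsilon_1d^2$ for all $i$.

Thus the chosen component is always large, and $n_i\ge\varepsilon_1d^2/2>\mu^2$. By \eqref{loss}, every large component that appears is new and has multiplicity one. Hence all the steps are possible. A general member $G^*$ of the last family satisfies (1) and (3). It satisfies (2) because all the components of $G$ but one have been kept constant, and the limit of the remaining one contains the last $C_t$.
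\end{proof}

We also need to know that joints can be created.

\begin{claim}\label{glue}
Let $D$ be an irreducible admissible curve of class $L$ or $L+jH$. Assume that $N=0$ or that $D$ is regular. Let $P\in|jH|$ be general, and let $J$ be a set of more than $F$ points of $D\cap P$. Then $D+P$ forms a regular pair with its nodes outside $J$, and all the nodes in $J$ can be smoothed keeping the other singularities.
\end{claim}

\begin{proof}
A section of $f^*K(E)$ agrees with a $2$-form of $S$ on one of the two components: on $P$ by \eqref{pad} if $N=0$, and on $D$ if $D$ is regular. On the other component the difference is a section of $f^*K$ vanishing on $J$, and so it is zero for reasons of degree. The same is true if one point is removed from $J$. Now apply Lemma \ref{reg}(1).
\end{proof}

We can now prove the proposition. By Lemma \ref{reg}(2), the curves of a stratum $V$ deform equigenerically to nodal curves. If $M=L+jH$, add to such a nodal curve a general member of $|jH|$. Denote by $[V]$ the $\sim_\delta$-class of the result in $\Div_{L+2jH}$. By \eqref{free}, the number of nodes is at least $\delta$ if $V$ has an adapted limit of index at most $g$. If $M=L+jH$, then index at most $g+d$ suffices, because of the added curve. One of these bounds will hold whenever we use $[V]$.

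Let $C$ be one of the curves $C_1,C_2$. We show by induction that \emph{for every $N<N_0$ there are points $x_1,\dots,x_N$ and a stratum $V\subset\Div_{L+jH}$ such that $[V]$ is the class of $C+P+Q$, and some frame is an adapted limit of $V$ of index $g$.}

Note first that (F2) holds for a general $P\in|jH|$ and any set of points of $P$ on given large curves. Indeed, any $p_g$ such points are general on these curves, and a large curve is not contained in a canonical divisor. So $C+P$ is a frame with $J=C\cap P$, and Claim \ref{glue} gives the case $N=0$. Assume that $V$ is given.

\smallskip
{\it Step 1: A special frame.} Let $T$, $G^*$ and $x$ be as in Lemmas \ref{family} and \ref{special}. Choose a general $P^*\in|jH|$, and let $J^*$ consist of all its points on the large components of $G^*$. By the choice of $j$, this is a frame, and $x$ is a test point of type (a). In the next two steps we show that it is an adapted limit of index $g$ of a stratum $V'$ with $[V']=[V]$.

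\smallskip
{\it Step 2: Attaching a new curve.} Let $G$ be a general point of $T$, close to $G^*$ in the specialization of Lemma \ref{special}. By Lemma \ref{family}, some frame $(G+Q,J')$ is an adapted limit of $V$ of index $g$. Let $P$ be general and close to $P^*$, and let $J\subset G\cap P$ consist of the points close to $J^*$. By Lemma \ref{special}(2), $G+P+Q$ is a double frame.

Take adapted curves $D\in V$ tending to $G+Q$, add to them general curves tending to $P$, and smooth the nodes near $J$ by Claim \ref{glue}. We find that the double frame is an adapted limit of index $g$ of a stratum $V_1\subset\Div_{L+2jH}$. By Lemma \ref{reg}(2), $[V_1]=[V]$.

\smallskip
{\it Step 3: Detaching the old curve.} We have $|J'|>p_g$. By Lemma \ref{transfer}(b), the double frame is a limit of tame curves $D'$ with nodes near a fixed non-empty subset of $J'$. Let $J''\subsetneq J'$ be the set of the remaining joints. Every component of $G$ that meets $J'$ is joined to $P$. Hence the complement of the $Q$-sheet in the normalization of $D'$ is connected.

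If $|J''|>p_g$, then $D'$ is irreducible, admissible, and adapted with respect to $J''$. Hence it is regular. We obtain a stratum with the same class and the same index, and repeat the step.

Suppose that $|J''|\le p_g$. Near $p\in J''$ the curve $D'$ has the form $\xi\eta=\tau_p$, with $\tau_p\ne0$. Cut $D'$ along the vanishing cycles and cap off the $Q$-sheet by the vanishing discs. This gives a cycle homologous to $Q$, over which any $\omega\in H^0(S,K)$ integrates to zero. Only the discs contribute to the integral, so
$$\sum_{p\in J''}\big(\omega(p)+o(1)\big)\tau_p=0,$$
where $\omega(p)$ is the coefficient of $d\xi\wedge d\eta$. By (F2), this forces $J''=\emptyset$.

Thus $D'=D''+Q'$, where $Q'$ is close to $Q$, and $D''$ is irreducible, admissible, and adapted to $(G+P,J)$ with index $g$. In particular, $D''$ is regular. By \eqref{pad} and (F2), $D'$ forms a regular pair with its nodes away from $J'$. So by Lemma \ref{reg}(2) the stratum of $D''$ has class $[V]$.

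Now let $G+P$ tend to $G^*+P^*$. Since there are finitely many strata, one of them is the required $V'$.

\smallskip
{\it Step 4: A new multiple point.} Let $\delta_x\le d$ be the $\delta$-invariant of $G^*$ at $x$. The general curve of an adapted branch of $V'$ has $\nu\le\delta_x$ nodes near $x$. Smoothing them, we get a stratum $V^+$ of the same class, with an adapted branch of index $g+\nu$ whose general curve is smooth near $x$. Lemma \ref{transfer}(a) provides irreducible curves $D\to G^*+P^*$ in this branch that have the singularity of $G^*$ at $x$.

This singularity has a $\delta$-constant deformation to an ordinary $\mu$-fold point at $x$ together with some nodes. To see this, observe that both coordinates of its parameterization are divisible by a function with $\mu$ zeroes. Make these zeroes simple, and perturb the two quotients generically.

By versality, the deformation is realized by curves close to $D$ with no change in the other singularities. These curves are irreducible, adapted, and admissible with respect to $x_1,\dots,x_N,x_{N+1}=x$. So they are regular, and infinitely many of them belong to one stratum $V''$. Its index is $g+\nu-\delta_x\le g$. By Lemma \ref{reg}(2), applied to $D$, we have $[V'']=[V^+]=[V]$.

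If $N+1<N_0$, then by \eqref{free} there are enough nodes off the $P$-sheet to raise the index to $g$ by smoothing. This completes the induction.

\smallskip
{\it Step 5: Conclusion.} For $N+1=N_0$, Step 4 gives an irreducible admissible curve $D\in V''$ with $N_0$ multiple points, and $N_0\binom\mu2\ge\delta$. Let $Q\in|jH|$ be general, let $\mathfrak a=\prod\mathfrak m_{x_i}^\mu$, and let $X$ be the normalization of $D$ at the $x_i$. Since $(Q-K).D>N_0\mu$, the sequence
$$0\to\CO_S(Q)\to\mathfrak a(D+Q)\to f_*\big(\omega_X(-E)\big)(Q-K)\to0$$
shows that $H^1(\mathfrak a(D+Q))=0$.

This vanishing defines an open subset of $S^{N_0}\times\Pic^0S$, over which the divisors in $\Div_{L+2jH}$ with multiplicity at least $\mu$ at the $N_0$ points form a projective bundle. The admissible curves form an open, hence connected, subset of this bundle. By Lemma \ref{reg}(2) with $Z=\emptyset$, the $\sim_\delta$-class obtained by splitting the multiple points into nodes is locally constant on it. So $[V'']$ does not depend on $C$. \qed

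\begin{proof}[Proof of Lemma \ref{key}]
Let $\CD$ be the total space of the arc over $R=\CC[[u]]$. After a base change, the minimal resolution $\CY$ of its normalization is semistable. Since the curves are adapted, $P$ is a component of the central fiber of $\CY$, and it meets the other components only over the joints. Over each joint there is a chain, possibly empty, connecting $P$ to a component of $G$. The same holds for $Q$.

Let $\CX$ be the intermediate model that coincides with $\CD$ near $x$ and near the joints, and with $\CY$ elsewhere. It is Gorenstein, its central fiber is reduced, and its generic fiber is the irreducible curve $X_u$.

Any point of $B_u$ that tends to a joint lies on a relative Cartier divisor of degree two, which meets each of the two branches once. So, after adding at most four points to $B_u$, we may assume that its closure $\CB\subset\CX$ is a Cartier divisor, of degree at most four on $P$ and on $Q$. This only strengthens the assertions. Put $\CL=f^*K(\CB)$, and let $\CW$ be the divisor $\xi^\ell=0$ near $x$. By the definition of $F$,
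\begin{equation}\label{total}
\sum_Y\max\big(0,\deg\CL(\CW)|_Y\big)\le F,
\end{equation}
where $Y$ runs over the components of the central fiber of $\CY$.

(2) The trace maps $H^0(\CX,\omega_{\CX/R}\otimes\CL^{-1})$ to $H^0(\CO_\CD(\CD))$. So it is enough to show that the restriction of the former module to $\CW$ is surjective. By duality, this restriction is the transpose of the coboundary
$$\partial:H^0(\CL(\CW)|_\CW)\to H^1(\CX,\CL).$$
If it is not surjective, then there is a principal part $\lambda$ along $\CW$, not divisible by $u$, such that $\partial\lambda$ is divisible by $u$ modulo torsion.

Let $\CH\subset\CX$ be a general sufficiently ample divisor. Every class in $H^1(\CL)$ is represented by a principal part along $\CH$. Hence there is a section $\varphi$ of $\CL(\CW+\CH)$ on the generic fiber whose principal part along $\CW$ is $\lambda$, and whose principal part along $\CH$ is divisible by $u$.

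Let $n_Y\in\mathbb Z$ be the order of the pole of $\varphi$ along $Y$, and let $\varphi_Y\ne0$ be the restriction of $u^{n_Y}\varphi$ to $Y$. If $n_Y\ge0$, then $\varphi_Y$ has no poles on $\CH$. Comparing degrees on $Y$, we get
$$\sum_{Y'\ne Y}(n_Y-n_{Y'})\,Y.Y'\le\deg\CL(\CW)|_Y .$$
Fix $m\ge0$ and sum over all $Y$ with $n_Y\ge m$. The edges of the dual graph within this set cancel, and each edge leaving it contributes at least one. By \eqref{total}, at most $F$ edges leave the set. On the other hand, a component $\Gamma$ of $G$ that meets $J$ is connected to $P$ by more than $F$ disjoint chains. Therefore
\begin{equation}\label{level}
n_\Gamma=n_P\quad\text{whenever}\quad\max(n_\Gamma,n_P)\ge0 .
\end{equation}

Suppose that $n_P\ge0$. By \eqref{level}, $u^{n_P}\varphi$ is a regular section of $\CL$ at all the points of $J$. Thus $\varphi_P\in H^0(\CL|_P)$, and by \eqref{pad} it is the restriction of some $\omega\in H^0(S,K)$. Replacing $\varphi$ by $\varphi-u^{-n_P}\omega$ decreases $n_P$ and keeps the principal parts. So we may assume that $n_P<0$. By \eqref{level}, we then have $n_\Gamma<0$ for all the components that meet $J$.

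For a test point of type (b) we also have $n_Q<0$. Otherwise $\varphi_Q$ would be a section of $\CL(\CW)|_Q$ vanishing on $J'\setminus\{x\}$, since the components of $G$ through these points have $n_\Gamma<0$. By \eqref{pad} it would come from $H^0(S,K)$, and by (F2) it would be zero.

In both cases $\varphi$ vanishes along every component of $D_0$ through $x$. Since $D_0$ is reduced at $x$, the section $\xi^\ell\varphi$ is divisible by $u$ in $\CL_x$. Hence $\lambda$ is divisible by $u$, which is a contradiction.

(1) Apply the same argument to a section $\varphi$ of $\CL$ on the generic fiber, scaled so that $n_P=0$. It shows that $\varphi_P\in H^0(S,K)$. The sections with $n_P\le0$ form a lattice in the space of all sections, and its reduction modulo $u$ embeds into $H^0(S,K)$. So the space has dimension at most $p_g$. It contains $H^0(S,K)$, since $K-M$ is not effective.
\end{proof}

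\subsection{Proof of Proposition \ref{marks}}

Let $D\in\Div_M$ be nodal, and let $Z$ be a set of $\delta$ nodes of $D$. Choose general $A_1,A_2\in|H|$ and a general $A_0\in|M+(a-2)H-D|$, and put $A=A_0+A_1+A_2$. By Lemma \ref{adj}, $(D+A,Z)$ is a smooth point of $U_{M+aH,\delta}$. Denote by $\Phi(D,Z)$ the component containing it. If $D\in|M|$, then $\Phi(D,Z)=\sigma_a(D,Z)$.

\smallskip
{\it Step 1: $\Phi(D,Z)$ does not depend on $Z$.} The variety $U_{M+aH,\delta}$ is open in the scheme $\widetilde U$ of divisors with $\delta$ distinct marked singular points. Suppose that one marked point is an ordinary triple point of $D+A_1+A_2$, and that the others are nodes of it. The adjoint ideal at a triple point is $\mathfrak m^2$. So, by Lemma \ref{adj}, the equations of $\widetilde U$ are independent, and $\widetilde U$ is smooth at this point. Hence, if the triple point is split into three nodes, then marking any one of them gives the same component.

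Let $z\in Z$. Passing $A_1$ through $z$, we move the mark from $z$ to a point $y\in A_1\cap D$. Passing $A_2$ through $y$, we move it further to a point $y'\in A_1\cap A_2$. The variety of triples $(A_1,A_2,y')$ is irreducible, so $\Phi(D,Z)$ depends only on $Z\setminus\{z\}$. Any two markings are related by exchanging one node at a time, and the assertion follows.

\smallskip
{\it Step 2: $\Phi(D)$ is locally constant.} Let $D'$ be close to $D$, and let $Z'$ be a set of $\delta$ nodes of $D'$. Then $Z'$ is close to a set $Z$ of nodes of $D$. The point $(D+A,Z)$ is smooth, so $\Phi(D',Z')=\Phi(D,Z)$. Thus $\Phi$ is constant on the classes of $\sim_\delta$. \qed

\section{Curves of arbitrary genus}

The assumption on the genus in Theorem \ref{main} can be dropped at the cost of a larger stabilization. In particular, the following statement covers rational curves and superabundant components.

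\begin{corollary}\label{allgenus}
For any $\alpha>0$ there exists $d_0=d_0(S,H,\alpha)$ such that, if $L$ has degree $d\ge d_0$ and $n\ge\alpha d$, then for every $\delta$ the component $\sigma_n(C,Z)$ is the same for all $(C,Z)\in U_{L,\delta}$.
\end{corollary}

\begin{proof}
A reduced curve in $|L|$ has at most $d$ components, so $\delta\le p_a(L)+d-1$. Put $n_1=\lfloor\alpha d/2\rfloor$ and $L_1=L+n_1H$. Then $p_a(L_1)-\delta\ge(n_1-1)d$, while the degree of $L_1$ is at most $(1+\alpha H^2)d$. So Theorem \ref{main} applies to $L_1$ and $n-n_1$, with $\varepsilon$ independent of $d$.
\end{proof}

Severi's approach to the plane case was to degenerate every nodal curve to a union of lines. This degeneration exists stably on every surface.

\begin{corollary}
In the setting of Theorem \ref{main}, let $L=kH$ with $k$ large. Then, for any $(C,Z)\in U_{L,\delta}$, the component $\sigma_n(C,Z)$ contains a union of $k+n$ hyperplane sections.
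\end{corollary}

\begin{proof}
A union of $k$ general hyperplane sections has $p_a(L)-O(k)\ge\delta$ nodes. So it underlies a point of $U_{L,\delta}$, and the theorem applies.
\end{proof}

We end with an example showing that some stabilization is needed in the range of Theorem \ref{main}. It uses the same covering construction as the examples in \cite{Ty14,LT23,Zah22}. Let $\pi:S'\to S$ be a connected \'etale double cover, and let $k$ be large. The image of a general curve in $|k\pi^*H|$ is an irreducible curve in $|2kH|$ with $\delta=k^2H^2$ nodes. Its normalization lifts to $S'$, and this property is preserved under equisingular deformations.

On the other hand, take $2k$ general hyperplane sections, mark $\delta$ nodes among the first $2k-a_0$ of them, and smooth the other nodes by Lemma \ref{stab}. By the Lefschetz theorem, $\pi$ is non-trivial over a hyperplane section that carries no marks. So the normalization of the resulting irreducible curve does not lift to $S'$. The two curves lie in different components of the same Severi variety, and by Theorem \ref{main} these components merge after adding $O(\sqrt k)$ hyperplane sections.

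\end{document}
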